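\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\ket}[1]{|#1\rangle}

\title{Sharp Bounds for Quantum Estimation of\\ Frequency Moments and R\'enyi Entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of estimating a \emph{frequency moment} with quantum queries. Given oracle access to a list with at most $n$ distinct symbols and empirical distribution $p$, the goal is to approximate $\sum_\ell p_\ell^\alpha$ within a constant factor. Equivalently, the goal is to approximate the R\'enyi entropy of order $\alpha$ within a constant additive error.

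We determine the query complexity of this problem, up to constant factors, for every fixed real $\alpha>1$. It is $\Theta(n^{\gamma(\alpha)})$, where $\gamma(2)=1/3$, $\gamma(3)=4/9$, $\gamma(\alpha)=1/2$ for all other $\alpha\le4$, and
\[
\gamma(\alpha)=\max_{j\ge2}\Big(1-\frac{1+j/\alpha}{4-2^{2-j}}\Big)\qquad\text{for }\alpha\ge4 .
\]
For constant accuracy and $1<\alpha<\infty$, this closes the gaps left by Montanaro and by Li and Wu.
\end{abstract}

\section{Introduction}

Suppose that we can query a long list in superposition, and we wish to measure how concentrated its entries are. Formally, let $x$ be a list of length $N$ over a finite alphabet $\Sigma$, containing at most $n$ distinct symbols. Let $p_\ell$ be the fraction of entries equal to $\ell$. For a fixed real $\alpha>1$, we want to estimate the power sum $\F_\alpha(p)=\sum_\ell p_\ell^\alpha$ to relative error $\eps$, with probability at least $2/3$. When $N=n$, this is the frequency moment problem studied by Montanaro~\cite{Mon16}. When $|\Sigma|=n$ and $N$ is arbitrary, it is the problem of estimating the R\'enyi entropy $(1-\alpha)^{-1}\log\F_\alpha(p)$ in the oracle model of~\cite{BHH11}, studied by Li and Wu~\cite{LW19}.

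The classical version of the task is well understood. For constant $\eps$ it takes $\Theta(n^{1-1/\alpha})$ samples if $\alpha$ is an integer, and $n^{1-o(1)}$ samples otherwise~\cite{AOST17}. For integer $\alpha$, the optimal estimator counts $\alpha$-wise collisions in the sample.

Quantum collision problems have recently seen much progress. Belovs's algorithm for $k$-distinctness~\cite{Bel12} is now known to be optimal~\cite{Bel26,AKV26}. Peng, Hou and Dong~\cite{PHD26} determined the cost of finding a collision in a list with prescribed, bounded multiplicities. Kayal, Magniez, Sen and Szab\'o~\cite{KMSS26} proved a quantum moment matching theorem: bounded multiplicity distributions that agree in their first $k-1$ moments take $\Omega(n^{(2^{k-1}-1)/(2^k-1)})$ queries to tell apart.

For the moments themselves, the bounds of~\cite{Mon16,LW19} meet, up to logarithmic factors, only at $\alpha=2$. Their upper bounds are $\widetilde O(n^{(1-1/\alpha)(1-2^{\alpha-2}/(2^\alpha-1))})$ for integer $\alpha$ and $\widetilde O(n^{1-1/(2\alpha)})$ otherwise (see also~\cite{WZL24}). Their lower bound is $\Omega(n^{1/3}+n^{1/2-1/(2\alpha)})$. A further lower bound for integer orders, from $k$-distinctness instances with a moment gap, is announced in~\cite{Sen26}. Note that the moment matching theorems of~\cite{KMSS26} do not go beyond $\sqrt n$, whereas the upper bound for integer orders approaches $n^{3/4}$. Entropy estimation is also studied with the weaker purified oracle, to which our lower bounds apply and our algorithm does not. Other recent preprints on quantum R\'enyi entropy estimation include~\cite{Wan26,XGL26,Xio26}. We use nothing from them, and have not compared their statements with ours order by order.

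\subsection{Our Results and Techniques}

Li and Wu~\cite{LW19} asked for the gaps between their bounds to be closed. We do this for constant accuracy and every finite order $\alpha>1$. Define
\[
g_j=1-\frac{1+j/\alpha}{4-2^{2-j}},\qquad
\beta=\max_{2\le j\le\lceil\alpha\rceil}g_j,\qquad
\gamma(\alpha)=\begin{cases}\beta&\text{if $\alpha$ is an integer,}\\ \max\{1/2,\beta\}&\text{otherwise.}\end{cases}
\]

\begin{theorem}[Main Result]\label{thm:main}
Fix $\alpha>1$ and $0<\eps<1$. There is a quantum algorithm that makes $O(n^{\gamma(\alpha)})$ queries to any list with at most $n$ distinct symbols, and estimates $\F_\alpha(p)$ to relative error $\eps$ with probability at least $2/3$. Conversely, for every constant $R>1$, approximating $\F_\alpha(p)$ within a factor $R$ with probability at least $2/3$ requires $\Omega(n^{\gamma(\alpha)})$ queries, even for lists of length $n$ over the alphabet $[2n]$.
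\end{theorem}

The theorem covers both versions of the problem (for alphabet size $n$, halve $n$ in the lower bound). The exponents for small integer orders compare as follows.
\begin{center}
\begin{tabular}{l|ccccc}
$\alpha$&2&3&4&5&6\\ \hline
Upper bound of~\cite{Mon16,LW19}&$1/3$&$10/21$&$11/20$&$92/155$&$235/378$\\
Theorem~\ref{thm:main}&$1/3$&$4/9$&$1/2$&$19/35$&$4/7$\\
Matching $\alpha-1$ moments~\cite{KMSS26}&$1/3$&$3/7$&$7/15$&$15/31$&$31/63$
\end{tabular}
\end{center}
For every integer $\alpha\ge3$, the true exponent lies strictly between the other two rows. In contrast to the classical setting, integrality helps only at $\alpha=2$ and $\alpha=3$. For large $\alpha$, the maximum is attained near $j=\log_2\alpha$, and $\gamma(\alpha)=3/4-\Theta((\log\alpha)/\alpha)$.

We now describe the two proofs and their relation to earlier work.

\paragraph{Query-Optimal Moment Estimator.}
Our approach has a parallel in the generalized uniformity tester of Diakonikolas, Kane and Stewart~\cite{DKS17}. The cost of a collision statistic is governed by the \emph{other} power sums of $p$. When those can be controlled, the worst-case analysis of the statistic is wasteful. In~\cite{DKS17}, the cost is a variance and the relevant power sums are the higher ones.

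In our setting, the cost is that of detecting a collision, and the relevant power sums are the lower ones. Montanaro~\cite{Mon16} draws a sample containing about one $\alpha$-wise collision and runs a worst-case $\alpha$-distinctness algorithm on it. However, the lower power sums are bounded in terms of $\F_\alpha(p)$ (Fact~\ref{fact:holder}). For $\alpha=3$ this is the inequality $\F_2^2\le\F_3$, whose equality case is what~\cite{BC17,DKS17} test. So the sample has few collisions of every lower order, and on such inputs detection is polynomially faster (Lemma~\ref{lem:claw}). That lemma is a reweighting of the construction in~\cite{Bel12}. It is closely related to the algorithm of~\cite{PHD26}, but we need a version that knows only upper bounds on the collision counts, so we prove it in full.

For non-integer $\alpha$, we write $\F_\alpha(p)$ as an integral of collision probabilities over all sample sizes. At each size we discard most of the alphabet at random, as Indyk and Woodruff~\cite{IW05} do for data streams, so that the sample is again sparse.

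\paragraph{Query Complexity Lower Bound.}
The $\Omega(\sqrt n)$ bound for non-integer orders is a moment matching argument, carried out one symbol at a time as in~\cite{KMSS26}. The $\Omega(n^\beta)$ bound needs a different instance: a uniformly random list, in which one symbol may have been made $m\approx n^{1/\alpha}$ times more likely.

We use a simple form of the compressed oracle~\cite{Zha19,HM23}, which records how many copies of that symbol the algorithm has seen. If the symbol is not heavy, the algorithm cannot aim its queries at it. This gives a recursion of the kind found in~\cite{LZ19,Bel26}. If the symbol is heavy, that argument fails. The new step is to take the state of the uniform run and multiply its component with $c$ recorded copies by $m^{c/2}$, for each $c<j$. We show that the result nearly follows the evolution of the heavy run (Lemma~\ref{lem:rescale}). Each cutoff $j$ corresponds to the exponent $g_j$.

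\subsection{Notation}
A query applies the unitary $\ket{b,\sigma}\mapsto\ket{b,\sigma+x_b}$ or its inverse, where $b$ is a position and the alphabet is identified with a cyclic group. We write $k=\lceil\alpha\rceil$, and $\Poi(\lambda)$ for a Poisson variable with mean $\lambda$. Implicit constants may depend on $\alpha$, $\eps$ and $R$.

We record some properties of the exponents. First, $g_1=\frac12(1-1/\alpha)<g_2=\frac23(1-1/\alpha)$. Second, $g_j<1/2$ when $j>\alpha$. Third, each $g_j$ is strictly increasing in $\alpha$, and at $\alpha=4$ we have $g_2=g_3=1/2>g_4$. Hence $\beta<1/2$ for $\alpha<4$, and $\beta>1/2$ for $\alpha>4$. In particular, $\gamma(\alpha)$ agrees with the formula in the abstract.

\section{Frequency Moment Estimator}

This section proves the upper bound in Theorem~\ref{thm:main}. Section~\ref{sec:tools} develops the collision subroutine, and Section~\ref{sec:code} states the algorithm. Sections~\ref{sec:cost} and~\ref{sec:correct} analyze its cost and its correctness.

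\subsection{Detecting Collisions in a Sparse List}\label{sec:tools}

We use two standard facts.

\begin{fact}\label{fact:holder}
Let $\nu>0$ and $w_\ell=\nu p_\ell$. If $\sum_\ell w_\ell^\alpha\le\nu$, then $\sum_\ell w_\ell^i\le\nu$ for all $1\le i\le\alpha$.
\end{fact}
\begin{proof}
By Jensen's inequality, $\E_{\ell\sim p}[w_\ell^{i-1}]\le\big(\E_{\ell\sim p}[w_\ell^{\alpha-1}]\big)^{(i-1)/(\alpha-1)}\le1$.
\end{proof}

\begin{fact}[Dual adversary bound~\cite{LMRSS11}]\label{fact:adv}
Let $f$ be a partial Boolean function on strings over a finite alphabet. Suppose that there are vectors $u_{y,b}$ and $v_{z,b}$ such that, for all $y\in f^{-1}(1)$ and $z\in f^{-1}(0)$,
\[
\sum_{b:\,y_b\ne z_b}\langle u_{y,b},v_{z,b}\rangle=1,\qquad \sum_b\|u_{y,b}\|^2\le T,\qquad\sum_b\|v_{z,b}\|^2\le T.
\]
Then $f$ can be computed with bounded error using $O(T)$ quantum queries, where the implicit constant is absolute.
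\end{fact}

Consider a string over $\Sigma\cup\{\bot\}$ whose positions are split into sets $V_1,\dots,V_k$. An \emph{$i$-claw} is a tuple in $V_1\times\dots\times V_i$ whose positions all hold the same symbol of $\Sigma$.

\begin{lemma}\label{lem:claw}
Fix an integer $L\ge k$. Suppose that $|V_i|\le s$ for all $i$. Suppose that the input is promised to contain each symbol of $\Sigma$ at most $L$ times, and to have at most $B_i$ $i$-claws for each $i<k$, where $B_i>0$. Let $\pi_1,\dots,\pi_{k-1}\in(0,1]$ and $P_i=\pi_1\cdots\pi_i$, with $P_0=1$. Then the existence of a $k$-claw can be decided with bounded error using
\[
O_{k,L}\Big(\sum_{i<k}\sqrt{s\,\pi_iP_iB_i}+\sqrt{s/P_{k-1}}\Big)
\]
queries.
\end{lemma}

\begin{proof}
We construct the vectors required by Fact~\ref{fact:adv}. Let $d=L+1$. A random \emph{seed} consists of the following independent choices, for each $i<k$.
\begin{itemize}
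\item Each $b\in V_i$ gets a \emph{color} in $\{0,1,\dots,d\}$. Each nonzero color has probability $\pi_i/(2d)$.
\item Each $\ell\in\Sigma$ gets a \emph{palette} $A_i(\ell)$, a uniformly random nonempty subset of $[d]$.
\end{itemize}
A position $b\in V_i$ with $i<k$ is \emph{revealed} in a string $z$ if $z_b\ne\bot$, the color of $b$ lies in $A_i(z_b)$, and either $i=1$ or some revealed position of $V_{i-1}$ holds $z_b$. The \emph{view} $\sigma(z)$ is the set of pairs $(b,z_b)$ with $b$ revealed. Let $K=\one[\sigma(y)=\sigma(z)]$.

For each positive input $y$, fix a $k$-claw $(a_1,\dots,a_k)$, and let $\ell$ be its symbol. For $0\le i<k$, let $E_i$ be the event that $a_h$ has color $\min A_h(\ell)$ for each $h\le i$, while all other positions of $V_1\cup\dots\cup V_{k-1}$ holding $\ell$ in $y$ have color $0$. Its probability $q_i$ is unchanged by conditioning on the palettes, and $q_i\ge2^{-L}(2d)^{-k}P_i$. Put
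\[
\Lambda=\prod_{h<k}(2^d-1)(-1)^{|A_h(\ell)|+1},\qquad \rho_i=\Lambda\,\one_{E_i}/q_i .
\]
We will use the identity
\begin{equation}\label{eq:ie}
\sum_{\emptyset\ne A\subseteq S}(-1)^{|A|+1}=1\qquad\text{for every nonempty finite set }S .
\end{equation}
It gives $\E[\rho_0]=1$. Also $|\rho_0|=O(1)$ and $\E[\rho_i^2]=O(1/P_i)$.

\begin{claim}\label{claim:ie}
For each positive $y$ and negative $z$, there is a number $c$ such that
\[
\E[\rho_iK]=c\cdot\one[z_{a_1}=\dots=z_{a_i}=\ell]\qquad\text{for all }0\le i<k .
\]
\end{claim}
\begin{proof}
On $E_i$, the positions revealed in $y$ with symbol $\ell$ are exactly $a_1,\dots,a_i$. So $K=0$ on $E_i$ unless $z_{a_1}=\dots=z_{a_i}=\ell$, which we now assume. We have $\E[\rho_iK]=\E[\Lambda K\mid E_i]$. A seed conditioned on $E_i$ can be obtained from a seed conditioned on $E_0$ by recoloring $a_1,\dots,a_i$.

Write $K=K'K''$, where $K'$ indicates that the views agree on all symbols other than $\ell$, and $K''$ that they agree on $\ell$. The factor $K'$ does not depend on the palettes of $\ell$. It is also unaffected by the recoloring, since $a_1,\dots,a_i$ hold $\ell$ in both strings.

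Let $\Gamma_h$ be the set of colors of the positions in $V_h\setminus\{a_1,\dots,a_i\}$ that hold $\ell$ in $z$. Since $a_1,\dots,a_i$ are revealed in $z$, we have $K''=1$ if and only if $A_h(\ell)\cap\Gamma_h=\emptyset$ for every $h\le\min\{i+1,k-1\}$. Each set $[d]\setminus\Gamma_h$ is nonempty, because $d>L$. By~\eqref{eq:ie}, the average of $\Lambda K''$ over the palettes of $\ell$ is therefore $1$, whatever the rest of the seed is. The claim follows with $c=\E[K'\mid E_0]$.
\end{proof}

Our vectors are functions of the seed, and their inner product is the expectation of the pointwise inner product. Distinct views label orthonormal vectors $\ket\sigma$. Each vector is a direct sum of two parts.

\emph{First part.} Let $\lambda=(sP_{k-1})^{-1/2}$. Set $u'_{y,a_{i+1}}=\lambda^{-1/2}\rho_i\ket{\sigma(y)}$ for $0\le i<k$, and $u'_{y,b}=0$ for all other $b$. Set $v'_{z,b}=\lambda^{1/2}\ket{\sigma(z)}$ for all $b$. As $z$ has no $k$-claw, there is a first $i$ with $z_{a_{i+1}}\ne\ell$. By Claim~\ref{claim:ie}, only this $i$ contributes, and
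\[
\sum_{b:\,y_b\ne z_b}\langle u'_{y,b},v'_{z,b}\rangle=c .
\]
The squared norms sum to $O(\sqrt{s/P_{k-1}})$ on each side.

\emph{Second part.} Order the positions so that $V_1$ comes first, then $V_2$, and so on. Let $\sigma_b(z)$ be the part of the view that precedes $b$, and let $r_b(z)$ indicate that $b$ is revealed in $z$. Given the seed, $r_b(z)$ is determined by $\sigma_b(z)$ and $z_b$. Considering the first position at which the two views differ, we get
\[
1-K=\sum_{b:\,y_b\ne z_b}\one[\sigma_b(y)=\sigma_b(z)]\,\big(r_b(y)+(1-r_b(y))r_b(z)\big).
\]
For $b\in V_i$ with $i<k$, let $e_b$ indicate that $b$ has a nonzero color. Let $\lambda_i=\sqrt{s\pi_i/(P_iB_i)}$, and set
\begin{align*}
u''_{y,b}&=\rho_0\,e_b\,\ket{\sigma_b(y)}\otimes\big(\lambda_i^{1/2}r_b(y),\ \lambda_i^{-1/2}(1-r_b(y))\big),\\
v''_{z,b}&=e_b\,\ket{\sigma_b(z)}\otimes\big(\lambda_i^{-1/2},\ \lambda_i^{1/2}r_b(z)\big).
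\end{align*}
For $b\in V_k$ both vectors are zero. Then
\[
\sum_{b:\,y_b\ne z_b}\langle u''_{y,b},v''_{z,b}\rangle=\E[\rho_0(1-K)]=1-c .
\]
In expectation, at most $s\pi_i$ positions of $V_i$ have a nonzero color. At most $P_iB_i$ are revealed, since each revealed position ends an $i$-claw whose colors are all nonzero. So on each side, $V_i$ contributes $O(\lambda_iP_iB_i+s\pi_i/\lambda_i)=O(\sqrt{s\pi_iP_iB_i})$ to the sum of squared norms.

The inner products of the two parts add up to $1$, and Fact~\ref{fact:adv} gives Lemma~\ref{lem:claw}.
\end{proof}

We apply the lemma when the claw counts decay geometrically.

\begin{lemma}\label{lem:sparse}
Let $m,C\ge1$ and $s>0$. In Lemma~\ref{lem:claw}, suppose that $|V_i|\le Cs$ and $B_i=Cm^{\alpha-i}$. Then $O_{k,L}\big(C\sqrt{sm}\cdot m^{\alpha(\beta-1/2)}\big)$ queries suffice.
\end{lemma}
\begin{proof}
Let $\tau=m^{-\alpha(1-\beta)}\le1$ and $\pi_i=\min\{1,m\tau^{2^{1-i}}\}$. Then $P_i\le m^i\tau^{2-2^{1-i}}$, and so $\pi_iP_iB_i\le Cm^{\alpha+1}\tau^2$.

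The sequence $m\tau^{2^{1-i}}$ is nondecreasing in $i$. Hence $P_{k-1}=m^{j-1}\tau^{2-2^{2-j}}$ for some $1\le j\le k$. The inequality $g_j\le\beta$ implies $m^{\alpha+j}\tau^{4-2^{2-j}}\ge1$, that is, $1/P_{k-1}\le m^{\alpha+1}\tau^2$. Every term in Lemma~\ref{lem:claw} is thus at most $C\sqrt{sm^{\alpha+1}}\,\tau$, which is the stated bound.
\end{proof}

\subsection{Pseudo-code for the \textsc{Moment-Estimate} Algorithm}\label{sec:code}

Algorithm~\ref{alg} uses constants $L\ge k$, $m_0\le1\le m_1$ and $\eta<1$. They depend only on $\alpha$ and $\eps$, and are fixed in Section~\ref{sec:correct}. For non-integer $\alpha$, it also uses
\[
c_\alpha=\int_0^\infty(1-e^{-1/u})^k\,u^{\alpha-1}\,du,
\]
which is finite because $k>\alpha$.

\begin{algorithm}[ht]
\caption{Query-optimal estimation of $\F_\alpha(p)$}\label{alg}
\begin{algorithmic}[1]
\Procedure{Moment-Estimate}{$n$}
\State $J\gets\lceil(\alpha-1)\log_2n\rceil$.
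\For{$i=0,\dots,J$}
\State Let $\phi$ be the median of $\Theta(J-i+1)$ runs of \textsc{Scaled}$(2^{i/(\alpha-1)})$.
\If{$\phi\ge3/8$ or $i=J$} \Return $2^{-i}\phi$.
\EndIf
\EndFor
\EndProcedure
\Statex
\Procedure{Scaled}{$\nu$}
\If{$\alpha$ is an integer}
\State $\xi\gets\eta^{k+1}$.
\State \Return $\eta^{-k}$ times the mean of $\lceil\xi^{-3}\rceil$ runs of \textsc{Trial}$(\nu,\nu^{1/k}/\eta,1,\xi)$.
\EndIf
\State Let $t_1\ge0$ be the least integer with $2^{t_1+1}m_0\ge m_1\nu^{1/\alpha}$.
\State Let $t^*=0$ if $\beta<1/2$, and $t^*=t_1$ otherwise.
\For{$t=0,\dots,t_1$}
\State $\xi_t\gets\eta^2/(1+|t-t^*|)^2$.
\State Let $Y_t$ be the mean of $\lceil\xi_t^{-3}\rceil$ runs of \textsc{Trial}$(\nu,m,\eta m^\alpha/\nu,\xi_t)$,
\Statex \hspace{5em}each with a fresh $m\in[2^tm_0,2^{t+1}m_0]$ drawn with density $1/(m\ln2)$.
\EndFor
\State \Return $\frac{\ln2}{\eta c_\alpha}\sum_tY_t$.
\EndProcedure
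\Statex
\Procedure{Trial}{$\nu,m,\delta,\xi$}
\State For each $i\le k$, let $V_i$ consist of $\Poi(\nu/m)$ independent uniform samples of positions of $x$.
\State Keep each symbol of $\Sigma$ independently with probability $\delta$.
\State Let $z$ be the string of sampled entries, with $\bot$ in place of each symbol not kept.
\State $C\gets4k/\xi$.
\If{some $|V_i|>C\nu/m$} \Return $0$.
\EndIf
\State Run Lemma~\ref{lem:sparse} on $z$ with $s=\nu/m$, with $\max\{m,1\}$ in place of $m$, and with error $\xi/2$.
\State \Return $1$ if it reports a $k$-claw, and $0$ otherwise.
\EndProcedure
\end{algorithmic}
\end{algorithm}

Repeated samples count as distinct positions of $z$. The string $z$ is never read in full. Each query to it is simulated by two queries to $x$.

\subsection{Bounding the Query Complexity}\label{sec:cost}

The bounds in this section hold whether or not $z$ satisfies the promise of Lemma~\ref{lem:sparse}. Every call to \textsc{Trial} has $m=\Omega(1)$. Including the repetitions that reduce the error to $\xi/2$, it makes
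\[
O\big(\xi^{-2}\sqrt\nu\cdot m^{\alpha(\beta-1/2)}\big)
\]
queries.

If $\alpha$ is an integer, then $m=\Theta(\nu^{1/\alpha})$ and $\xi$ is a constant. So \textsc{Scaled}$(\nu)$ costs $O(\nu^\beta)$.

Otherwise, it costs
\[
O\Big(\sqrt\nu\sum_{t=0}^{t_1}(1+|t-t^*|)^{10}\,2^{t\alpha(\beta-1/2)}\Big).
\]
Here $\beta\ne1/2$, because $\alpha\ne4$. The exponential factor therefore decays geometrically away from $t^*$, and the sum is within a constant factor of its term at $t^*$. As $2^{t_1}=\Theta(\nu^{1/\alpha})$, the cost is $O(\nu^{\max\{1/2,\beta\}})$.

In both cases \textsc{Scaled}$(\nu)$ costs $O(\nu^{\gamma(\alpha)})$. The total is
\[
O\Big(\sum_{i\le J}(J-i+1)\,2^{i\gamma(\alpha)/(\alpha-1)}\Big)=O(n^{\gamma(\alpha)}).
\]

\subsection{Correctness Proof}\label{sec:correct}

Fix $\nu\ge1$. Write $w_\ell=\nu p_\ell$ and $W=\sum_\ell w_\ell^\alpha$, and define
\[
G(m)=\sum_\ell(1-e^{-w_\ell/m})^k,\qquad U(m)=\sum_\ell\Pr[\Poi(kw_\ell/m)>L].
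\]
We first analyze a single trial.

\begin{claim}\label{claim:trial}
If $W\le\nu$ and $\delta\le\min\{1,m^\alpha/\nu\}$, then
\[
\big|\Pr[\textsc{Trial}(\nu,m,\delta,\xi)=1]-\delta G(m)\big|\le(\delta G(m))^2+\delta U(m)+\xi .
\]
\end{claim}
\begin{proof}
The numbers of samples of symbol $\ell$ in $V_i$ are independent $\Poi(w_\ell/m)$ variables. So the symbols form $k$-claws independently, each with probability $\delta(1-e^{-w_\ell/m})^k$. The probability that $z$ has a $k$-claw is therefore between $\delta G(m)-(\delta G(m))^2$ and $\delta G(m)$.

For $i<k$, Fact~\ref{fact:holder} bounds the expected number of $i$-claws:
\[
\delta\sum_\ell(w_\ell/m)^i\le\delta\nu m^{-i}\le m^{\alpha-i}\le\max\{m,1\}^{\alpha-i}.
\]
By Markov's inequality, the bounds on the sizes $|V_i|$ and on the claw counts all hold except with probability $2k/C=\xi/2$. Some kept symbol occurs more than $L$ times with probability at most $\delta U(m)$. When neither failure occurs, the subroutine errs with probability at most $\xi/2$.
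\end{proof}

\begin{lemma}\label{lem:scaled}
The constants can be chosen so that, whenever $W\le\nu$, the output of \textsc{Scaled}$(\nu)$ is within $\eps/8$ of $W/\nu$ with probability at least $2/3$.
\end{lemma}
\begin{proof}
By Chebyshev's inequality, the mean of $\lceil\xi^{-3}\rceil$ independent bits is within $\xi$ of its expectation except with probability $\xi$. We consider the two branches separately.

\medskip\noindent{\bf Case I: $\alpha$ is an integer.}
Take $L=k$. Here $m=\nu^{1/k}/\eta$ and $\delta=1\le m^k/\nu$. We have $w_\ell/m\le\eta$ for all $\ell$, and $\sum_\ell(w_\ell/m)^k=\eta^kW/\nu\le\eta^k$. Since $t^k(1-kt)\le(1-e^{-t})^k\le t^k$ for $0\le t\le1$, it follows that
\[
G(m)=\eta^kW/\nu+O(\eta^{k+1}),\qquad U(m)\le\sum_\ell(kw_\ell/m)^{k+1}=O(\eta^{k+1}),
\]
with implicit constants depending only on $k$. By Claim~\ref{claim:trial}, the output is $W/\nu+O(\eta)$ except with probability $\eta^{k+1}$. It suffices to take $\eta$ small.

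\medskip\noindent{\bf Case II: $\alpha$ is not an integer.}
Substituting $m=w_\ell u$ in each term gives
\begin{equation}\label{eq:mellin}
\int_0^\infty G(m)m^{\alpha-1}dm=c_\alpha W,\qquad\int_0^\infty U(m)m^{\alpha-1}dm=h_LW,
\end{equation}
where $h_L=\int_0^\infty\Pr[\Poi(k/u)>L]\,u^{\alpha-1}du$. For $L\ge k$ the probability in this integral is at most $\min\{1,(k/u)^{k+1}\}$. So $h_L\to0$ as $L\to\infty$, by dominated convergence.

The inequality $(1-e^{-t})^k\le\min\{t,t^\alpha,t^k\}$ gives
\begin{equation}\label{eq:G}
G(m)\le\min\big\{\nu/m,\ \nu/m^\alpha,\ \nu^{k/\alpha}/m^k\big\}.
\end{equation}
The algorithm samples $m$ from $I=[m_0,2^{t_1+1}m_0]$. By the first and third bounds in~\eqref{eq:G}, the part of the first integral in~\eqref{eq:mellin} outside $I$ is at most
\[
\nu\Big(\frac{m_0^{\alpha-1}}{\alpha-1}+\frac{m_1^{\alpha-k}}{k-\alpha}\Big).
\]

Require $\eta\le(2m_1)^{-\alpha}$. Then $\delta=\eta m^\alpha/\nu\le1$ on $I$, so Claim~\ref{claim:trial} applies. The second bound in~\eqref{eq:G} gives $\delta G(m)\le\eta$, and hence $(\delta G(m))^2\le\eta\,\delta G(m)$. Integrating the claim against $dm/(\eta m)$, and using~\eqref{eq:mellin} and $\sum_t\xi_t\le2\eta^2$, we obtain
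\[
\Big|\frac{\ln2}{\eta}\sum_t\E[Y_t]-\frac1\nu\int_IG(m)m^{\alpha-1}dm\Big|\le\eta c_\alpha+h_L+2\eta .
\]
Except with probability $2\eta^2$, every $Y_t$ is within $\xi_t$ of its expectation. In that event the output differs from $W/\nu$ by at most
\[
\frac1{c_\alpha}\Big(\frac{m_0^{\alpha-1}}{\alpha-1}+\frac{m_1^{\alpha-k}}{k-\alpha}+h_L+\eta c_\alpha+4\eta\Big).
\]
Choose $m_0$ small, $m_1$ and $L$ large, and then $\eta$ small.
\end{proof}

It remains to analyze the outer loop. In round $i$ we have $W/\nu=2^i\F_\alpha(p)$, which is at most $1$ for $i=0$. If it is at most $1$ in round $i$, then by Lemma~\ref{lem:scaled} the median $\phi$ is within $\eps/8$ of it, except with probability $2^{i-J}/6$. These probabilities sum to at most $1/3$. Suppose that none of these failures occurs.

If $\phi<3/8$, then $2^i\F_\alpha(p)<1/2$, so the hypothesis of Lemma~\ref{lem:scaled} holds in the next round. This cannot happen for $i=J$, because $\F_\alpha(p)\ge n^{1-\alpha}\ge2^{-J}$. If $\phi\ge3/8$, then $2^i\F_\alpha(p)\ge1/4$, and the output has relative error at most $\eps/2$. This proves the upper bound.

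\section{Query Complexity Lower Bound}

We prove two bounds. The first is $\Omega(\sqrt n)$, for non-integer $\alpha<4$. The second is $\Omega(n^\beta)$, for integer $\alpha$ and for all $\alpha>4$. Together they give $\Omega(n^{\gamma(\alpha)})$ for every $\alpha>1$. All lists in this section have length $n$, and $n$ is large. We write $f(x)=n^\alpha\F_\alpha(p)$ for the sum of the $\alpha$-th powers of the multiplicities.

\paragraph{Non-integer orders below 4.}
We need two multiplicity distributions that agree in many integer moments and differ in the moment of order $\alpha$. The construction combines geometrically spaced nodes, as in~\cite{RRSS09}, with quadratically spaced nodes, as in~\cite{Spa08}.

\begin{lemma}\label{lem:match}
Let $\alpha\in(1,4)$ be a non-integer, and let $R'\ge1$. There is a constant $A$ such that, for every integer $r\ge1$, there are random variables $Z_0,Z_1$ with positive integer values at most $Ar^2$ that satisfy:
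\begin{itemize}
\item[(i)] $\E[Z_0^i]=\E[Z_1^i]$ for $i=1,\dots,r$;
\item[(ii)] $\E[Z_0^8],\E[Z_1^8]\le A$;
\item[(iii)] $\E[Z_1^\alpha]\ge R'\,\E[Z_0^\alpha]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $q\ge2$ and $Y\ge4q^9$ be integers. Take the nodes $q^0,\dots,q^9$ and $y_h=Yh^2$ for $1\le h\le r$. Give node $v$ the weight
\[
\mu(v)=\frac{\prod_hy_h}{\prod_{v'\ne v}(v-v')} .
\]
These are proportional to the coefficients of a divided difference, so $\mu$ annihilates all polynomials of degree at most $r+8$.

We have $1/2\le\prod_h(1-q^i/y_h)\le1$, and $|q^i-q^l|$ is within a factor $2$ of $q^{\max\{i,l\}}$ for $l\neq i$. Hence $|\mu(q^i)|=\Theta(q^{-45-i(i-1)/2})$, with absolute constants. For the other nodes,
\[
|\mu(y_h)|=\frac{y_h}{\prod_{i=0}^9(y_h-q^i)}\prod_{l\ne h}\frac{l^2}{|l^2-h^2|}
=\frac{y_h}{\prod_{i=0}^9(y_h-q^i)}\cdot\frac{2(r!)^2}{(r-h)!\,(r+h)!}\le\frac{2^{11}}{y_h^9}.
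\]
Given $q$, we can thus choose $Y$, independently of $r$, so that $\sum_h|\mu(y_h)|y_h^8\le q^{-45}$.

Now $|\mu(q^i)|q^{i\alpha}=\Theta(q^{-45+e_i})$, where $e_i=i\alpha-i(i-1)/2$. We have $e_0=0$ and $e_{i+1}-e_i=\alpha-i$. Since $\alpha$ is not an integer, $e_i$ has a strict maximum at $i=k$. So for a large enough constant $q$, the node $q^k$ contributes at least $R'$ times as much to $\sum_v|\mu(v)|v^\alpha$ as all other nodes together.

Let $Z_1$ have law proportional to $|\mu|$ on the nodes where $\mu$ has the sign of $\mu(q^k)$. Let $Z_0$ have law proportional to $|\mu|$ on the remaining nodes. The two normalizing constants are equal, which gives (i) and (iii). They are at least $|\mu(1)|=\Omega(q^{-45})$, which gives (ii).
\end{proof}

Apply the lemma with $R'=15R^2$ and $r=\lfloor\sqrt{n/(2A)}\rfloor$. Let $n'=\lfloor n/(4\E[Z_0])\rfloor=\Theta(n)$. Given multiplicities $c_1,\dots,c_{n'}$, choose uniformly random disjoint sets of positions with these sizes. Write the symbol $n+i$ on the $i$-th set, and write the symbol $b$ at every remaining position $b$. If $\sum_ic_i>n$, use an arbitrary fixed list instead.

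Draw the $c_i$ independently, all from $Z_0$ or all from $Z_1$. By (ii) and Chebyshev's inequality, with probability $1-o(1)$ we have $f(x)\le2n'\E[Z_0^\alpha]+n\le7n'\E[Z_0^\alpha]$ in the first case, and $f(x)\ge n'\E[Z_1^\alpha]/2$ in the second. So an approximation within a factor $R$ distinguishes the two cases.

Consider an algorithm with $T\le r/2$ queries, and switch the $c_i$ from $Z_0$ to $Z_1$ one at a time. When $c_i$ is switched, the other multiplicities have a sum with mean at most $n/4$ and fourth central moment $O(n^2)$. So their sum is at most $n/2$, except with probability $O(n^{-2})$.

Fix such multiplicities and their sets of positions. At least $n/2\ge Ar^2$ positions remain. The acceptance probability is a polynomial of degree at most $2T$ in the bits indicating which of them lie in the $i$-th set. Its average over sets of size $c_i$ is a polynomial of degree at most $2T$ in $c_i$~\cite{BBCMW01}. By (i), the switch leaves its expectation unchanged.

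The acceptance probabilities in the two cases therefore differ by $O(n'/n^2)=o(1)$. Hence $\Omega(r)=\Omega(\sqrt n)$ queries are necessary.

\paragraph{Integer orders and orders above 4.}
For $1\le m\le n$, define a distribution $\mathcal D_m$ on lists over $[n]$ as follows. Choose $\ell\in[n]$ uniformly. Each entry independently equals $\ell$ with probability $m/n$, and is otherwise uniform on $[n]\setminus\{\ell\}$. Under $\mathcal D_1$, the list is uniformly random and independent of $\ell$.

Let $m=Dn^{1/\alpha}$, where $D$ is a large constant. We use three properties:
\begin{enumerate}
\item Under $\mathcal D_1$, we have $f(x)\le100k^kn$ with probability at least $0.99$.
\item Under $\mathcal D_m$, we have $f(x)\ge(D/2)^\alpha n$ with probability $1-o(1)$.
\item For a small enough constant $\zeta>0$, no algorithm with at most $T=\zeta n^\beta$ queries distinguishes $\mathcal D_1$ from $\mathcal D_m$ with advantage $1/4$.
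\end{enumerate}
The first follows from Markov's inequality, since a $\mathrm{Bin}(n,1/n)$ variable has $k$-th moment at most $k^k$. The second holds because $\ell$ occurs at least $m/2$ times with probability $1-o(1)$. If $(D/2)^\alpha>100k^kR^2$, the three properties imply the lower bound. It remains to prove the third.

We purify the input. One register holds $\ell$ in uniform superposition, and there is one \emph{cell} $\mathbb C^n$ for each position. All operators below are controlled on $\ell$. Let $\ket u$ be the uniform superposition over $[n]\setminus\{\ell\}$. Under $\mathcal D_m$, each cell starts in the state
\[
\cos\theta_m\ket u+\sin\theta_m\ket\ell,\qquad\text{where }\sin\theta_m=\sqrt{m/n},\quad 0\le\theta_m\le\pi/2 .
\]
This is the image of $\ket u$ under the rotation by $\theta_m$ in the plane spanned by $\ket u$ and $\ket\ell$. We change basis by undoing this rotation in every cell, which does not affect the output of the algorithm.

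In the new basis, every cell starts in $\ket u$, whatever $m$ is. A query $O$ becomes $S_m^{-1}OS_m$, where $S_m$ rotates the cell named by the query register. Let $a$ act on that cell as $\ket u\langle\ell|$. Then
\begin{equation}\label{eq:rot}
S_m^{\pm1}=I\pm\sqrt{m/n}\,(a^\dagger-a)-(1-\cos\theta_m)(a^\dagger a+aa^\dagger).
\end{equation}
Let $\Pi_c$ project onto the states in which exactly $c$ cells hold $\ket\ell$, and let $\Pi_{\ge c}=\sum_{c'\ge c}\Pi_{c'}$. We have $a^\dagger\Pi_c=\Pi_{c+1}a^\dagger$, and both $a^\dagger a$ and $aa^\dagger$ commute with every $\Pi_c$.

A run now consists of at most $2T$ \emph{rotation steps} $S_m^{\pm1}$, interleaved with unitaries that do not depend on $m$ and commute with every $\Pi_c$. Put $\tau=14T/n$, and assume $\tau\le1$. We first study the uniform run.

\begin{lemma}\label{lem:light}
In the run on $\mathcal D_1$:
\begin{itemize}
\item[(i)] the state $\psi$ just before any rotation step satisfies $\|a\psi\|\le3/\sqrt n$;
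\item[(ii)] every state $\psi$ satisfies $\|\Pi_{\ge c}\psi\|^2\le\tau^{2-2^{1-c}}$ for all $c\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
Between the two rotation steps of a query, the queried cell is in the original basis. At that time $\|a\psi\|^2$ is the probability that the queried position holds $\ell$. This equals $1/n$, because $\ell$ is independent of the list. Just before the first rotation step, the norm is larger by at most $\|S_1-I\|\le\sqrt{2/n}$. This proves (i).

For (ii), let $b_c$ be the maximum of $\|\Pi_{\ge c}\psi\|^2$ over the run. Then $b_0=1$. For $c\ge1$, the quantity starts at $0$ and changes only in rotation steps. The only amplitude that such a step moves across the threshold is exchanged between the components
\[
\psi_u=aa^\dagger\Pi_{c-1}\psi\qquad\text{and}\qquad\psi_\ell=a^\dagger a\,\Pi_c\psi .
\]
After the step, the second component has norm at most $\|\psi_\ell\|+\|\psi_u\|/\sqrt n$. We have $\|\psi_u\|\le\sqrt{b_{c-1}}\le1$, and $\|\psi_\ell\|\le3/\sqrt n$ by (i). So the step increases $\|\Pi_{\ge c}\psi\|^2$ by at most
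\[
2\|\psi_\ell\|\|\psi_u\|/\sqrt n+\|\psi_u\|^2/n\le7\sqrt{b_{c-1}}/n .
\]
Thus $b_c\le\tau\sqrt{b_{c-1}}$, and (ii) follows by induction.
\end{proof}

The next lemma compares the two runs.

\begin{lemma}\label{lem:rescale}
Let $j\ge2$ be an integer, and put
\[
\Delta^2=\sum_{c=1}^{j-1}m^c\tau^{2-2^{1-c}},\qquad\kappa=n\,m^j\tau^{4-2^{2-j}} .
\]
If $\Delta\le1$, then the final states of the runs on $\mathcal D_1$ and $\mathcal D_m$ are at distance at most $\Delta+\sqrt\kappa+2\tau m^{j/2}$.
\end{lemma}
\begin{proof}
Let $M=\sum_{c=0}^{j-1}m^{c/2}\Pi_c$. For every state $\psi$ of the uniform run, Lemma~\ref{lem:light}(ii) gives
\[
\|M\psi-\psi\|^2\le\sum_{c=1}^{j-1}m^c\|\Pi_{\ge c}\psi\|^2\le\Delta^2 .
\]
In particular, $\|M\psi\|\le2$. We show that $M\psi$ stays close to the state of the heavy run.

The two vectors are equal at the start, and $M$ commutes with all steps other than the rotation steps. The heavy run is unitary. So the final distance between them is at most the sum, over the rotation steps, of
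\[
\big\|(S_m^{\pm1}M-MS_1^{\pm1})\psi\big\|,
\]
where $\psi$ is the state of the uniform run before the step. We bound the three terms that arise from~\eqref{eq:rot}.

The terms containing $a^\dagger$ cancel at every level except the top one:
\[
\sqrt{m/n}\;a^\dagger M-\sqrt{1/n}\;Ma^\dagger=\sqrt{m^j/n}\;a^\dagger\,\Pi_{j-1}.
\]
By Lemma~\ref{lem:light}(ii), they contribute at most $\big(m^j\tau^{2-2^{2-j}}/n\big)^{1/2}$.

For the terms containing $a$, note that $\|aM\psi\|=\|Ma^\dagger a\psi\|$. So both $\|aM\psi\|$ and $\|Ma\psi\|$ are at most $m^{(j-1)/2}\|a\psi\|$. By Lemma~\ref{lem:light}(i), these terms contribute at most $6m^{j/2}/n$.

The remaining term is $(\cos\theta_m-\cos\theta_1)(a^\dagger a+aa^\dagger)M\psi$. Since $1-\cos\theta_m\le m/n$, its norm is at most $2m/n\le2m^{j/2}/n$.

There are at most $2T=\tau n/7$ rotation steps, so the errors sum to at most $\sqrt\kappa+2\tau m^{j/2}$. Adding $\|M\psi-\psi\|\le\Delta$ for the final state proves the lemma.
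\end{proof}

We can now establish the third property. Choose $j\ge2$ with $g_j=\beta$. We have $j\le\alpha$. This is clear for integer $\alpha$, and for $\alpha>4$ it holds because $\beta>1/2$. With $m=Dn^{1/\alpha}$ and $\tau=14\zeta n^{\beta-1}$, the powers of $n$ in $\kappa$ cancel:
\[
\kappa=D^j(14\zeta)^{4-2^{2-j}} .
\]
This can be made arbitrarily small by the choice of $\zeta$. Since $\tau\le1$ and $j\le\alpha$,
\[
(\tau m^{j/2})^4\le\kappa\,m^j/n\le\kappa D^j,
\]
so $\tau m^{j/2}$ is arbitrarily small as well.

Finally, the logarithm of $m^c\tau^{2-2^{1-c}}$ is convex in $c$. So the largest term of $\Delta^2$ is the first or the last. The first is $m\tau\le\tau m^{j/2}$. The last is $\kappa/(nm\tau^2)$, which tends to $0$ because $nm\tau^2=\Theta(n^{2(\beta-g_1)})$ and $\beta>g_1$.

For small $\zeta$ and large $n$, Lemma~\ref{lem:rescale} therefore shows that the final states are at distance less than $1/8$. The acceptance probabilities then differ by less than $1/4$. This proves the third property and completes the proof of Theorem~\ref{thm:main}.

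\section{Conclusions}

We have determined the quantum query complexity of approximating the frequency moments and R\'enyi entropies of a list, for every fixed order $\alpha>1$ and constant accuracy. For $\alpha\ge4$, the hardest instance is a single heavy symbol in a uniform background. For large $\alpha$, its difficulty comes from collisions of order about $\log_2\alpha$, rather than $\alpha$.

Our analysis does not give the optimal dependence on $\eps$, and it bounds only the number of queries. What is the complexity when $\eps$ tends to $0$ with $n$? Can the same exponents be achieved in running time?

\end{document}
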